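\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prob}[theo]{Problem}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{ex}[theo]{Example}
\newtheorem{step}{Step}
\newtheorem{setting}[theo]{Setting}

\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\OX}{\mathcal O}
\newcommand{\calF}{\mathcal F}
\newcommand{\calH}{\mathcal H}
\newcommand{\calX}{\mathcal X}
\newcommand{\Fa}{\mathcal F^{\mathrm{alg}}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\adeg}{\widehat{deg}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Der}{Der}
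\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Alb}{Alb}

\begin{document}

\title[Arithmetic semipositivity for foliations]
{Arithmetic semipositivity theorem\\ for canonical divisors of foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an arithmetic counterpart of the theorem of Campana and P\u aun on
canonical divisors of foliations. For a purely transcendental foliation
$\calF$ of any rank over $\Qb$, the algebraic points of height at most $B$
satisfy $h_{K_{\calF}}\geq -C\log B$ outside a proper Zariski closed subset.
No assumption is made on the singularities or on the $p$-curvatures.
For foliations by curves, we obtain an arithmetic form of Miyaoka's bend and
break: every regular point with $h_{K_{\calF}}<-C\log(2+h)$ lies on a leaf
isomorphic to $\PP^1$ or $\Aff^1$, whose degree is explicitly bounded.
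\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Foliations with `negative' canonical divisor}

Our varieties and foliations are defined over $\Qb$. A guiding principle in
the birational geometry of a foliation $\calF$ on a smooth projective variety
$X$ is that negativity of the canonical divisor $K_{\calF}$ is caused by
algebraic subvarieties tangent to $\calF$. The first two results below make
this principle precise, and the third is their best known arithmetic relative.

\begin{itemize}
\item (Miyaoka's bend and break, \cite{Miy87,SB92}).
If $\calF$ is regular along a curve $\Gamma$ with $K_{\calF}\cdot\Gamma<0$,
then a general point of $\Gamma$ lies on a rational curve $R$ tangent to
$\calF$ with
$\deg R\leq 2\dim X\cdot\deg\Gamma/(-K_{\calF}\cdot\Gamma)$.

\item (Pseudo-effectivity, \cite{BM16,Bos01,CP19}).
If $\calF$ is \emph{purely transcendental} (i.e., it contains no non-zero
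algebraically integrable foliation), then $K_{\calF}$ is pseudo-effective.

\item (Bost's criterion, \cite{Bos01}, extending \cite{CC85}).
If $\calF$ is closed under $p$-th powers modulo almost all primes $p$, then a
leaf through an algebraic point is algebraic, provided that it satisfies a
Liouville condition.
\end{itemize}

Under the analogy between function fields and number fields, the curve
$\Gamma$ becomes a point $x\in X(\Qb)$, and the numbers $\deg\Gamma$ and
$K_{\calF}\cdot\Gamma$ become the Weil heights $h(x)$ and $h_{K_{\calF}}(x)$.
This raises the problem of finding the arithmetic forms of the first two
results. Bost's criterion does not provide them, since its hypothesis modulo
$p$ is expected to hold only for algebraically integrable foliations. Without
that hypothesis, the $p$-adic radius of a leaf is in general only
$p^{-1/(p-1)}$, and the product of these radii is zero.

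Pseudo-effectivity does give $h_{K_{\calF}}\geq-\varepsilon h-C_\varepsilon$
outside a proper closed subset, but with no control on $C_\varepsilon$.
Moreover, no argument using only the numerical class can give more than
$h_{K_{\calF}}\geq -C\sqrt{1+h}$, because of non-torsion elements of
$\Pic^0(X)$. The closest earlier estimates known to us concern tangent spaces
of abelian varieties, whose slopes are bounded linearly in the Faltings height
in \cite{Gra01,Gau19}. Transcendence methods have also been applied to leaves
of foliations in \cite{Gas10,Bin22}, for the different purpose of studying the
algebraic points on a leaf.

\subsection{Heights with respect to canonical divisors of foliations}

We show that both results hold for algebraic points, up to an error which is
logarithmic in the height. Below, $h$ is the Weil height of a fixed projective
embedding of $X$, and $\Fa\subset\calF$ is the largest algebraically
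integrable subfoliation.

\begin{theo}\label{thm-main}
Let $\calF$ be a foliation of any rank on a smooth projective variety $X$, and
set $L:=K_{\calF}-K_{\Fa}$. Then there is a constant $C$ such that, for every
$B\geq2$, the set
\[
\{x\in X(\Qb)\mid h(x)\leq B,\ h_L(x)<-C\log B\}
\]
is not Zariski dense. The same holds for $L=K_{\calF}$ if
$\kappa(K_{\Fa})\geq0$, in particular if $\calF$ is purely transcendental.
\end{theo}

Thus the constant $C_\varepsilon$ above grows at most logarithmically.

\begin{cor}\label{cor-main}
For $L$ as in Theorem \ref{thm-main}, there is a constant $C$ such that, for
every $0<\varepsilon\leq1/2$, the inequality
$h_L+\varepsilon h\geq-C\log(1/\varepsilon)$ holds outside a proper Zariski
closed subset depending on $\varepsilon$.
\end{cor}

In rank one, we can treat each point separately and produce a rational curve
through it. The degree bound has the same shape as Miyaoka's.

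\begin{theo}\label{thm-curve}
Let $\calF$ be a foliation of rank one on a smooth projective variety $X$.
Then there is a constant $C$ with the following property. If $x\in X(\Qb)$ is
a regular point of $\calF$ with $h_{K_{\calF}}(x)<-C\log(2+h(x))$, then
\begin{enumerate}
\item the leaf through $x$ is an algebraic curve isomorphic to $\PP^1$ or
$\Aff^1$;
\item its closure $R$ satisfies
\[
\deg R\leq\frac{2\,(h(x)+1)}{-h_{K_{\calF}}(x)-C\log(2+h(x))}.
\]
\end{enumerate}
\end{theo}

Since $\log B$ grows more slowly than $\sqrt B$, Theorem \ref{thm-main} sees
more than the numerical class of $K_{\calF}$. Abundance fails for foliations
(see \cite{McQ08}), but the next theorem shows that, under the hypothesis of
Theorem \ref{thm-main}, the failure cannot come from twisting a semi-ample
divisor by $\Pic^0(X)$. For $K_X$, results of this type are proved by Hodge
theory in \cite{CKP12}.

\begin{theo}\label{thm-abund}
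Let $\calF$ be a foliation on a smooth projective variety $X$ with
$\kappa(K_{\Fa})\geq0$. If $K_{\calF}$ is numerically equivalent to a
semi-ample $\QQ$-divisor, then $\kappa(K_{\calF})$ equals the numerical
dimension of $K_{\calF}$.
\end{theo}

\begin{ex}
Let $P$ be a non-torsion line bundle of degree zero on an elliptic curve, and
set $V:=\OX\oplus P\oplus P^2$. The nilpotent shift $V\to V\otimes P$ defines
a foliation of rank one on $\PP(V)$ whose canonical divisor is the pullback of
$P$ and whose leaves are isomorphic to $\Aff^1$. Hence the hypothesis on
$K_{\Fa}$ cannot be dropped from Theorem \ref{thm-abund}, and $\Aff^1$ cannot
be dropped from Theorem \ref{thm-curve}, even when $K_{\calF}$ is nef.
\end{ex}

\subsection{Strategy of the proof and open problems}

The proof in \cite{CP19} has three steps.
\begin{enumerate}
\item If $K_{\calF}$ is not pseudo-effective, it is negative on a movable
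curve class.
\item The maximal destabilizing subsheaf for this class is closed under the
Lie bracket.
\item A foliation with positive minimal slope is algebraically integrable.
\end{enumerate}
We follow this outline. Generic sequences of points are a familiar substitute
for movable classes (cf.\ \cite{BDHS24}). However, the points may come close
to the singular locus of a subsheaf at every place, and then the Lie bracket
and the higher derivatives are out of control. Our main construction uses the
sequence only to assign weights to prime divisors, and takes a fixed smooth
volume form at the archimedean places. The outcome is a product formula on the
function field, similar to those of \cite{Mor00}, for which each derivative
costs only a logarithm. Step (3) then becomes an estimate of an interpolation
determinant, in the spirit of \cite{Lau91,Bos01}.

Two questions remain open. Theorem \ref{thm-main} says nothing about the
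algebraic part, and Theorem \ref{thm-curve} is restricted to rank one.

\begin{prob}
Does Theorem \ref{thm-main} hold for $L=K_{\calF}$ whenever the general leaf
of $\Fa$ is not uniruled? If $\calF$ is regular of any rank, does every point
with $h_{K_{\calF}}<-C\log(2+h)$ lie on a rational curve tangent to $\calF$?
\end{prob}

\subsection*{Organization of the paper}
Section \ref{sec-pre} collects the results that we quote. Section
\ref{sec-slope} contains the proofs of Theorem \ref{thm-main} and Corollary
\ref{cor-main}. Section \ref{sec-curve}, which is independent of it, contains
the proof of Theorem \ref{thm-curve}. Theorem \ref{thm-abund} is deduced in
Section \ref{sec-abund}.

\section{Preliminary results}\label{sec-pre}

\subsection{Notation and conventions}

A \emph{foliation} is a saturated subsheaf $\calF\subset T_X$ closed under the
Lie bracket, and $\OX_X(K_{\calF})=(\det\calF)^*$. Leaves are taken in the
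regular locus $X\setminus\Sing\calF$. Heights are absolute and logarithmic,
and $h_L$ denotes a fixed Weil height of $L$ (see \cite{BG06}). For a number
field $k$, we let $|\cdot|_v$ extend the usual absolute values of $\QQ$ and set
$n_v:=[k_v:\QQ_v]/[k:\QQ]$. A sequence in $X(\Qb)$ is \emph{generic} if each
proper closed subset contains only finitely many of its terms. Every Zariski
dense subset of $X(\Qb)$ contains a generic sequence when $\dim X>0$.

\subsection{Algebraic parts and multiplicity estimates}

\begin{lemm}\label{lem-base}
There are a dominant rational map $\varphi\colon X\dashrightarrow Y$ to a
smooth projective variety and a purely transcendental foliation $\calH$ on $Y$
such that
\begin{enumerate}
\item no prime divisor of $X$ is mapped into a subset of codimension $\geq2$;
\item $K_{\calF}-K_{\Fa}\sim\varphi^*K_{\calH}+G$ for an effective divisor $G$.
\end{enumerate}
\end{lemm}

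\begin{proof}
By \cite[\S2.3]{LPT18}, we have $\calF=\varphi^{-1}\calH$ with $\calH$ purely
transcendental, where $\varphi$ induces $\Fa$. Only finitely many prime
divisors violate (1). Their valuations restrict to multiples of divisorial
valuations of $\Qb(Y)$, so (1) holds on a higher model of $Y$. Then
$d\varphi\colon\calF/\Fa\to\varphi^*\calH$ is, in codimension one, a
generically bijective map of vector bundles. Its determinant gives (2).
\end{proof}

\begin{theo}[\cite{Gab99}]\label{thm-gab}
Let $\theta$ be a polynomial vector field of degree $\leq q$ on $\CC^N$ with
$\theta(x)\neq0$. If a polynomial of degree $\leq m$, where $m\geq1$, does not
vanish identically on the trajectory through $x$, then its order at $x$ along
this trajectory is at most $c(N,q)\,m^{2N}$.
\end{theo}

\subsection{Adelic curves}\label{subsec-adelic}

Let $K$ be a countable field of characteristic zero. A \emph{proper adelic
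structure} on $K$ is a measure space $(\Omega,\nu)$ with absolute values
$|\cdot|_\omega$ on $K$ such that $\log|f|_\omega$ is integrable with integral
zero for every $f\in K^*$ (see \cite[Chapter 3]{CM20}). We assume that the
archimedean $|\cdot|_\omega$ extend the usual absolute value of $\QQ$ and form
a set of measure one.

Let $\|\cdot\|_\omega$ be the Hermitian norm on $K_\omega^m$ for archimedean
$\omega$, and the maximum norm otherwise. For $g\in K^m\setminus\{0\}$, set
$\hgt(g):=\int\log\|g\|_\omega\,d\nu$. The product formula shows that
$\hgt(g)\geq0$.

We also use the rescaled norms $e_\omega\|\cdot\|_\omega$, where
$\log e_\omega$ is integrable. A subquotient $E$ of $K^m$ with basis
$D_1,\dots,D_r$ inherits norms and has the degree
\[
\adeg E:=-\int\log\|D_1\wedge\dots\wedge D_r\|_\omega\,d\nu,
\]
which is additive in exact sequences. Its slope is $\adeg E/r$. We write
$\mu_{\max}(E)$ for the supremum of the slopes of non-zero subspaces, and
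$\mu_{\min}(E)$ for the infimum of the slopes of non-zero quotients. The next
statement is the lower bound of Chen and Moriwaki for the minimal slope of a
tensor product, applied to a quotient of rank one of $E^{\otimes T}$.

\begin{theo}[{\cite[Corollary 5.6.2]{CM20}}]\label{thm-tensor}
There is a constant $c(r)$, depending only on $r=\dim E$, such that every
non-zero multilinear form $\Phi\colon E^T\to K$ satisfies
\[
\int\log\|\Phi\|_\omega\,d\nu\geq T\,(\mu_{\min}(E)-c(r)),
\]
where $\|\Phi\|_\omega$ is the operator norm.
\end{theo}

\subsection{Green functions}

Let $M$ be a connected complex projective manifold with the Fubini--Study
metric of an embedding, and let $dV$ be the volume form normalized to have
mass one.

\begin{lemm}\label{lem-green}
There are a constant $A$ and Green functions $g_Z$, additive in the divisor
$Z$, such that
\begin{enumerate}
\item $g_Z\geq-A\deg Z$ if $Z$ is effective;
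\item $g_{\operatorname{div}f}=-\log|f|+\int\log|f|\,dV$ for every rational
function $f\neq0$.
\end{enumerate}
Moreover $\int\|df/f\|\,dV\leq A\deg(f)_\infty$, where $(f)_\infty$ is the
polar divisor.
\end{lemm}

\begin{proof}
The Green kernel of the Laplacian is bounded below, and its gradient in one
variable is bounded in $L^1$ uniformly in the other (see
\cite[Chapter 4, \S2]{Aub98}). Define $g_Z$ as the integral of this kernel over
$Z$, normalized according to the Poincar\'e--Lelong formula. Then (2) holds,
and (1) follows because the volume of $Z$ is proportional to $\deg Z$.
Differentiating (2) gives the last assertion.
\end{proof}

\section{Slopes of foliations along generic sequences}\label{sec-slope}

\subsection{Setting and goal for this section}

\begin{setting}\label{setting}
Let $\varphi\colon X\dashrightarrow Y$ and $\calH\neq0$ be as in Lemma
\ref{lem-base}. Fix a non-degenerate embedding $Y\subset\PP^N$ and a number
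field $k$ over which all these data are defined. Set $K:=k(Y)\subset k(X)$, and
let $u=(1,u_1,\dots,u_N)\in K^{N+1}$ be the vector of coordinates.

For a non-zero vector $g=(g_j)$ with entries in $K$, let $Z(g)$ be the divisor
on $Y$ whose coefficient along a prime divisor is $-\min_j\ord(g_j)$, and set
$d(g):=\deg\varphi^*Z(g)$. By Lemma \ref{lem-base}(1), the coefficient of
$\varphi^*Z(g)$ along a prime divisor $Z\subset X$ is $-\min_j\ord_Z(g_j)$.

We embed $\Der(K/k)$ into $\bigwedge^2K^{N+1}$ by $\iota(D):=u\wedge Du$. This
is the generic fiber of the subbundle
$T_Y\subset\bigwedge^2k^{N+1}\otimes\OX_Y(2)$. For an absolute value $\omega$
on $K$, we set
\[
\|D\|_\omega:=\|u\wedge Du\|_\omega/\|u\|_\omega^2 .
\]
For a subspace $E\subset\Der(K/k)$, let $p_E$ be a Pl\"ucker vector of
$\iota(E)$. Let $H\subset\Der(K/k)$ be the generic fiber of $\calH$.

Finally, let $(x_i)$ be a generic sequence in $X(\Qb)$ with $h(x_i)\leq B$,
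where $B\geq2$. In this section, $c$ denotes positive constants which may
change from line to line but do not depend on $(x_i)$ or $B$.
\end{setting}

Our goal is the following inequality.

\begin{theo}\label{thm-seq}
In Setting \ref{setting}, we have
$\limsup_i h_{\varphi^*K_{\calH}}(x_i)\geq-c\log B$.
\end{theo}

\subsection{The adelic structure attached to a generic sequence}

Let $X(\CC)$ be the disjoint union of the complex manifolds given by the
embeddings $k\to\CC$. Let $dV$ be the probability measure on $X(\CC)$ which is
proportional to the Fubini--Study volume. Let $\Omega_\infty\subset X(\CC)$ be
the set of points lying on no divisor defined over $k$. It has full measure.

\begin{prop}\label{prop-adelic}
After passing to a subsequence, there is a proper adelic structure
$(\Omega,\nu)$ on $K$, with archimedean part $(\Omega_\infty,dV)$ and
$|f|_\omega=|f(\omega)|$ there, which has the following properties.
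\begin{enumerate}
\item $\hgt(g)\geq d(g)$ for every $g$.
\item $|\hgt(g)-h_{\varphi^*Z(g)}(x_i)|\leq c(g)$ for $i\gg0$, where $c(g)$
does not depend on the sequence or on $B$.
\item There is a function $\kappa\colon\Omega\to[1,\infty)$ with
$\int\log\kappa\,d\nu\leq c$ such that
\begin{enumerate}
\item if $\omega$ is non-archimedean, $|f|_\omega\leq1$ and
$\|D_1\|_\omega,\dots,\|D_a\|_\omega\leq1$, then
$|D_1\cdots D_af|_\omega\leq\kappa(\omega)^a$;
\item if $\omega\in\Omega_\infty$ and $f\neq0$, then
$|Df|_\omega\leq\kappa(\omega)\,\|D\|_\omega\,\|df/f\|(\omega)\,|f|_\omega$,
where $\|df/f\|$ is computed on $X(\CC)$.
\end{enumerate}
\end{enumerate}
\end{prop}

\begin{proof}
\setcounter{step}{0}
\begin{step}[{\bf Construction}]
By \cite[Theorem 8.2]{dJ96}, there are a regular integral scheme $\calX$,
projective and flat over $\ZZ$, and a generically finite surjective morphism
$\pi\colon\calX_{\QQ}\to X$. Lift each $x_i$ to a point $x_i'$ of $\calX$. For
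a divisor $W$ on $\calX$ not containing $x_i'$, let $(x_i'\cdot W)$ be the sum
of the local intersection numbers at the finite places, normalized as for
heights. For a prime divisor $Z$ on the $k$-variety $X$ and $i\gg0$, set
\[
h_i(Z):=(x_i'\cdot\overline{\pi^*Z})+g_Z(x_i).
\]
Here $g_Z$ is given by Lemma \ref{lem-green} on each component of $X(\CC)$,
and $g_Z(x_i)$ is its average over the conjugates of $x_i$. Then
\[
h_i(Z)\geq-A\deg Z\quad\text{and}\quad|h_i(Z)-h_Z(x_i)|\leq c(Z).
\]
In particular $h_i(Z)$ is bounded in $i$. For a component $V$ of the fiber of
$\calX$ over a prime $p$, we have $0\leq(x_i'\cdot V)\leq\log p$. There are
countably many $Z$ and $V$, so we may assume that all these sequences converge.

Let $\Omega$ be the disjoint union of $\Omega_\infty$, the set of all $Z$, and
the set of all $V$. Put $|f|_Z:=e^{-\ord_Zf}$, $|f|_V:=e^{-\ord_V\pi^*f}$, and
\[
\nu(Z):=\lim_ih_i(Z)+(A+1)\deg Z,\qquad\nu(V):=\lim_i\,(x_i'\cdot V).
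\]
For $f\in K^*$ and $i\gg0$, the product formula for the algebraic number
$f(x_i)$ and Lemma \ref{lem-green}(2) give
\[
\sum_Z\ord_Z(f)\,h_i(Z)+\sum_V\ord_V(\pi^*f)\,(x_i'\cdot V)=\int\log|f|\,dV.
\]
As $\sum_Z\ord_Z(f)\deg Z=0$, the structure $(\Omega,\nu)$ is proper.
\end{step}

\begin{step}[{\bf Proof of (1) and (2)}]
Replacing $\nu(Z)$ by $\nu(Z)-\deg Z\geq0$ gives another proper adelic
structure. Its height is $\hgt(g)-d(g)$, which is therefore non-negative. This
proves (1).

The places $Z$ contribute $\lim_ih_i(\varphi^*Z(g))+(A+1)d(g)$ to $\hgt(g)$.
The contribution of $\Omega_\infty$ depends only on $g$. Only finitely many $V$
contribute, and $\nu(V)\leq\log p$ for each of them. This proves (2).
\end{step}

\begin{step}[{\bf Proof of (3)}]
For $\omega=Z$, the valuation ring of $\omega$ in $K$ is either $K$ or the
local ring of a prime divisor of $Y$. A derivation with $\|D\|_\omega\leq1$
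preserves this ring, so we can take $\kappa(Z)=1$.

For the other places, we may assume that $u_1,\dots,u_s$ is a transcendence
basis of $K/k$. Extend the derivations $\partial_j=\partial/\partial u_j$ to
$k(X)$, and then to the function field of $\calX$. On $K$ we have
\[
D=\sum_{j=1}^sD(u_j)\,\partial_j\quad\text{with}\quad
|D(u_j)|_\omega\leq\|D\|_\omega\|u\|_\omega^2 .
\]
Hence (b) holds with $\kappa=1+\|u\|^2\sum_j\|\partial_j\|$, where
$\|\partial_j\|$ is the length of the rational vector field $\partial_j$ on
$X(\CC)$. The logarithm of this function is integrable.

On each member $\operatorname{Spec}R$ of a finite affine cover of $\calX$, we
have $\partial_j(R)\subset b^{-1}R$ for some non-zero $b\in R$. Thus
$\partial_j$ maps $\OX_{\calX,V}$ into $b^{-1}\OX_{\calX,V}$ whenever $V$ meets
$\operatorname{Spec}R$. Since $\partial_j(p)=0$, the operator norm of
$\partial_j$ for $|\cdot|_V$ is at most $|bp|_V^{-1}$. It is at most $1$ if
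$|b|_V=1$ and $p$ is a uniformizer at $V$. These two conditions and
$\|u\|_V=1$ hold for almost all $V$. So (a) holds with constants $\kappa(V)$
which do not depend on the sequence and are almost all equal to $1$. The bound
on $\int\log\kappa\,d\nu$ follows from $\nu(V)\leq\log p$. \qedhere
\end{step}
\end{proof}

We fix this structure and set $\eta:=2+\hgt(u)$. By Proposition
\ref{prop-adelic}(2), we have $\eta\leq cB$. For a subspace
$E\subset\Der(K/k)$ of dimension $r$, we have
\begin{equation}\label{eq-deg}
\adeg E=2r\hgt(u)-\hgt(p_E).
\end{equation}
In particular, slopes are bounded above. Moreover, by Proposition
\ref{prop-adelic}(1),
\begin{equation}\label{eq-small}
d(p_E)\leq2r\eta\quad\text{whenever}\quad\adeg E\geq0.
\end{equation}

\subsection{Estimates of derivatives}

Let $E\subset\Der(K/k)$ have dimension $r\geq1$. A \emph{chart} of $E$ consists
of an index $i$, giving coordinates $y_l:=u_l/u_i$, and a set $J$ of $r$
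indices such that $D\mapsto(Dy_j)_{j\in J}$ is an isomorphism $E\simeq K^J$.
Let $(D_j)_{j\in J}$ be the corresponding basis of $E$. Each $D_jy_l$ is, up to
sign, a ratio of two coordinates of $p_E$. If $E$ is closed under the Lie
bracket, then the $D_j$ commute.

For $\omega\in\Omega$, choose $i$ with $|u_i|_\omega$ maximal, and then $J$ with
maximal minor. We call this chart \emph{adapted to $\omega$}. By Cramer's rule,
$|y_l|_\omega\leq1$ and $|D_jy_l|_\omega\leq1$. Hence $(D_j)$ is an orthonormal
basis if $\omega$ is non-archimedean. If $\omega$ is archimedean, then
$\|D_j\|_\omega\leq c$, and the coefficients of any $D\in E\otimes K_\omega$ in
this basis are bounded by $c\|D\|_\omega$.

The following lemma plays the role of Nevanlinna's lemma on the logarithmic
derivative.

\begin{lemm}\label{lem-der}
Assume that $\adeg E\geq0$, and let $m,t\geq1$. Assume that $t\leq2$ or that
$E$ is closed under the Lie bracket. Then there is a function
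$\gamma\colon\Omega\to[1,\infty)$ with
$\int\log\gamma\,d\nu\leq c\log(mt\eta)$ such that, in a chart adapted to
$\omega$,
\[
|D_{j_1}\cdots D_{j_a}f|_\omega\leq\gamma(\omega)^a
\]
for all $a\leq t$ and all monomials $f$ of degree $\leq m$ in the $y_l$. The
constant $c$ does not depend on $E$, $m$, or $t$.
\end{lemm}

\begin{proof}
At the non-archimedean places, take $\gamma=\kappa$. Let $\mathcal S$ be the
set of all non-zero functions $D_{j_1}\cdots D_{j_a}f$ as in the statement,
taken over all charts. By the assumption on $t$ and $E$, it has at most
$c(m+1)^N(t+1)^r$ elements.

In a given chart, let $P$ be the sum of the polar divisors on $Y$ of all $y_l$
and all $D_jy_l$. By \eqref{eq-small}, we have $\deg\varphi^*P\leq c\eta$. The
poles of the vector field $D_j$ are bounded by $P$. So, if the poles of a
function $g$ are bounded by $bP$, those of $D_jg$ are bounded by $(b+2)P$.
Therefore every $g\in\mathcal S$ has a polar divisor of degree at most
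$c(m+2t)\eta$ on $X$.

Set $F:=1+\sum_{g\in\mathcal S}\|dg/g\|$. By Jensen's inequality and Lemma
\ref{lem-green},
\[
\int\log F\,dV\leq\log\int F\,dV\leq c\log(mt\eta).
\]
Since $|f|_\omega\leq1$, repeated use of Proposition \ref{prop-adelic}(3)(b)
shows that we can take $\gamma=c\kappa F$ on $\Omega_\infty$.
\end{proof}

\subsection{Bound for the maximal slope}

\begin{prop}\label{prop-alg}
Let $E\neq0$ be closed under the Lie bracket and not algebraically integrable.
Then $\mu_{\min}(E)\leq c\log\eta$.
\end{prop}

\begin{proof}
We may assume that $\adeg E\geq0$. Let $r:=\dim E$, and let $K_0\subset K$ be
the field of functions killed by $E$. Since $E\subset\Der(K/K_0)$ and equality
would mean algebraic integrability, the transcendence degree of $K/K_0$ is at
least $r+1$.

Fix $m\geq1$, and let $f\in K^t$ be the vector of all monomials of degree $m$
in the entries of $u$, where $t=\binom{m+N}{N}$. Let $W_a\subset K^t$ be the
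$K$-span of the vectors $D_1\cdots D_bf$ with $0\leq b\leq a$ and
$D_1,\dots,D_b\in E$. By the Leibniz rule and the assumption on brackets, the
map
\[
E^a\to W_a/W_{a-1},\qquad(D_1,\dots,D_a)\mapsto D_1\cdots D_af,
\]
is multilinear and symmetric, and its image spans the target. Hence
$\dim W_a\leq\binom{a+r}{r}$. If $W_a=W_{a+1}$, then $W_a$ is stable under $E$.
So the chain stops at some $a<t$, with final term $W$.

Set $M:=\dim W$. Since $W$ is stable under $E$, its basis in reduced echelon
form has entries in $K_0$. As $f\in W$, the entries of $f$ span a $K_0$-space
of dimension at most $M$. Some $r+1$ of the $u_l$ are algebraically independent
over $K_0$, and thus
\[
M\geq\binom{m+r+1}{r+1}.
\]
Let $a_1\leq\dots\leq a_M$ be the sequence in which $a$ occurs
$\dim W_a/W_{a-1}$ times, and set $T:=\sum a_\alpha$. For
$a=\lfloor(M/2)^{1/r}\rfloor$, we have $\dim W_{a-1}\leq a^r\leq M/2$. Hence
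$T\geq aM/2$, which gives
\begin{equation}\label{eq-T}
T/M\geq c^{-1}m^{1+1/r}\qquad\text{for }m\geq c.
\end{equation}

Choose $M$ coordinates of $K^t$ on which $W$ projects isomorphically. For words
$w_\alpha$ of length $a_\alpha$ in elements of $E$, let $\Phi(w_1,\dots,w_M)$
be the corresponding minor of the matrix with rows $w_1f,\dots,w_Mf$. By the
isomorphism $\det W\simeq\bigotimes_a\det(W_a/W_{a-1})$, this defines a
non-zero multilinear form $\Phi\colon E^T\to K$. Replacing $u$ by $u/u_i$ does
not change the spaces $W_a$, and it multiplies $\Phi$ by $u_i^{-mM}$.

We evaluate $\Phi$ on the basis of a chart adapted to $\omega$. Lemma
\ref{lem-der} gives
\[
\|\Phi\|_\omega\leq\|u\|_\omega^{mM}\gamma(\omega)^T
\]
at the non-archimedean places. At the archimedean places, the same bound holds
with an additional factor $M!\,c^T$. Since $\dim W_0=1$, we have $T\geq M-1$,
and so $M!\leq M^T$. Integrating and applying Theorem \ref{thm-tensor}, we
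obtain
\[
\mu_{\min}(E)\leq\frac{mM}{T}\,\eta+c\log(m\eta).
\]
By \eqref{eq-T}, the first term is at most $1$ for some $m\leq c\eta^r$.
\end{proof}

\begin{prop}\label{prop-max}
We have $\mu_{\max}(H)\leq c\log\eta$.
\end{prop}

\begin{proof}
We may assume that $\lambda:=\mu_{\max}(H)\geq1$. Choose a subspace
$E\subset H$ of dimension $r\geq1$ with $\adeg E\geq r\lambda-1\geq0$. By
additivity of the degree, we have $\mu_{\min}(E)\geq\lambda-1$, and every
subspace $Q\subset H/E$ satisfies $\adeg Q\leq\lambda\dim Q+1$.

If $E$ is closed under the Lie bracket, then it is not algebraically
integrable, because $\calH$ is purely transcendental. In this case Proposition
\ref{prop-alg} gives the result.

Otherwise, the bracket induces a non-zero $K$-bilinear map
$\beta\colon E\times E\to H/E$. Let $Q$ be the span of its image, and set
$q:=\dim Q$. In an adapted chart, we have
$[D_j,D_{j'}]y_l=D_jD_{j'}y_l-D_{j'}D_jy_l$. Hence Lemma \ref{lem-der} with
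$m=1$ and $t=2$ gives $\int\log\|\beta\|_\omega\,d\nu\leq c\log\eta$. Choose a
generator $\xi$ of $\det Q$ and write
\[
\beta(D_1,D_1')\wedge\dots\wedge\beta(D_q,D_q')
=\Phi(D_1,D_1',\dots,D_q,D_q')\,\xi .
\]
Then $\Phi\neq0$ and $\|\Phi\|_\omega\|\xi\|_\omega\leq\|\beta\|_\omega^q$. By
Theorem \ref{thm-tensor},
\[
2q(\lambda-c)\leq\int\log\|\Phi\|_\omega\,d\nu
\leq\adeg Q+cq\log\eta\leq q\lambda+1+cq\log\eta .
\]
Thus $\lambda\leq c\log\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-seq}]
Let $r$ be the rank of $\calH$. Since $\calH$ is saturated in
$\bigwedge^2k^{N+1}\otimes\OX_Y(2)$, we have
$Z(p_H)\sim K_{\calH}+2rZ(u)$. By \eqref{eq-deg} and Propositions
\ref{prop-adelic}(2) and \ref{prop-max}, the chosen subsequence satisfies
\[
h_{\varphi^*K_{\calH}}(x_i)\geq-\adeg H-c\geq-c\log\eta\geq-c\log B
\]
for $i\gg0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
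The height of a divisor with an effective multiple is bounded below outside a
proper closed subset. So the second assertion follows from the first. By Lemma
\ref{lem-base}(2), the first reduces in the same way to the divisor
$\varphi^*K_{\calH}$, and we may assume that $\calH\neq0$. Take $C$ larger than
the constant of Theorem \ref{thm-seq}. Then the set in question contains no
generic sequence, so it is not Zariski dense.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-main}]
Suppose that a generic sequence satisfies
$h_L(x_i)+\varepsilon h(x_i)<-C'\log(1/\varepsilon)$. The divisor $K_{\calH}$
is pseudo-effective by \cite{CP19}, and hence so is $L$. Thus
$h_L+(\varepsilon/2)h$ is bounded below outside a proper closed subset, and
$h(x_i)$ is bounded. We may assume that $h(x_i)\to b$. Theorem \ref{thm-main}
gives
\[
\varepsilon b-C\log(b+2)\leq-C'\log(1/\varepsilon).
\]
Minimizing the left-hand side over $b\geq0$ shows that this is impossible when
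$C'$ is large in terms of $C$.
\end{proof}

\section{Rational curves through points of negative height}\label{sec-curve}

We now prove Theorem \ref{thm-curve}. After showing that the leaf is algebraic,
we use its algebraicity to enlarge the $p$-adic discs on it, as in \cite{DR79}.
We then lift the discs to cyclic covers. The use of covers is modeled on the
arithmetic Lefschetz--Nori theorems of \cite{BC22}.

\subsection{Setting and leading determinants}

Write $X\subset\PP^N$, with coordinates $X_0,\dots,X_N$, and let
$\theta\in H^0(X,T_X(K_{\calF}))$ define $\calF$. Choose $d$ and finitely many
sections $s_j$ generating $\OX_X(d)(-K_{\calF})$. Extend $s_j\theta/X_i^d$ to a
polynomial vector field $\theta_{ij}$ on the affine space $\{X_i\neq0\}$, whose
coordinates we denote by $y$. In this section, $c$ denotes constants
independent of $x$.

Let $x$ be a regular point with coordinate vector $\tilde x$, and let $e\neq0$
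be a vector tangent to the leaf at $x$. We work over a sufficiently large number
field, use maximum norms at all places, and write $h:=h(x)$. We have
$\theta_{ij}(x)=\tilde x_i^{-d}\sigma_je$, where $\sigma=(\sigma_j)$ is a
coordinate vector of $(s_j(x))$. Setting $\rho_v:=|\sigma|_v/|\tilde x|_v^d$,
we get
\begin{equation}\label{eq-lambda}
\lambda:=\sum_vn_v\log\rho_v\geq-h_{K_{\calF}}(x)-c.
\end{equation}
Let $b_v$ be the maximum of $1$ and the $v$-adic absolute values of the
coefficients of all $\theta_{ij}$, so that $\sum n_v\log b_v\leq c$. At each
place $v$, we use indices $i,j$ with $|\tilde x_i|_v$ and $|\sigma_j|_v$
maximal. Then $|y(x)|_v\leq1$. The vector field
$D_v:=\tilde x_i^d\sigma_j^{-1}\theta_{ij}$ satisfies $D_v(x)=e$, and its
coefficients are bounded by $b_v/\rho_v$.

\begin{lemm}\label{lem-det}
Let $w_1,\dots,w_M$ be linearly independent power series in $\tau$, and let
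$a_1<\dots<a_M$ be the orders of the non-zero elements of their span. Let
$\Delta$ be the determinant of the coefficients of $\tau^{a_\alpha}$ in
$w_\beta$. Then $\Delta\neq0$. It is unchanged by a substitution
$\tau\mapsto\tau+O(\tau^2)$, and it is multiplied by $g(0)^M$ when all
$w_\beta$ are multiplied by a unit $g$.
\end{lemm}

\begin{proof}
After a change of basis, we may assume that $w_\alpha$ has order $a_\alpha$.
Then $\Delta$ is the product of the leading coefficients.
\end{proof}

We fix a formal parameter $\tau$ on the leaf with $d\tau(e)=1$, and a lift of
the formal leaf to the affine cone through $\tilde x$. In this way, homogeneous
forms become power series. Note that $T:=\sum a_\alpha\geq M(M-1)/2$.

\subsection{Proof of Theorem \ref{thm-curve}}

By \eqref{eq-lambda}, we may assume that $\lambda/\log(2+h)$ is larger than any
constant that appears below.

\setcounter{step}{0}
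\begin{step}[{\bf Algebraicity of the leaf}]
Let $R$ be the Zariski closure of the leaf, and set $m:=\lceil4h\rceil+1$. We
claim that $R$ is a curve of degree $\delta\leq m$. Suppose not. A general
projection to $\PP^2$ then shows that the forms of degree $m$ span a space of
dimension $M\geq\binom{m+2}2$ on $R$. Apply Lemma \ref{lem-det} to a basis of
this space consisting of monomials. By Theorem \ref{thm-gab}, we have
$M-1\leq a_M\leq cm^{2N}$.

At a place $v$, we compute $\Delta':=\Delta\prod a_\alpha!$ using the time of
the flow of $D_v$ as the parameter. This gives
\[
\Delta'=\tilde x_i^{mM}\det\big((D_v^{a_\alpha}f_\beta)(x)\big),
\]
where the $f_\beta$ are monomials of degree $\leq m$ in $y$. Hence
\[
|\Delta'|_v\leq
\begin{cases}
|\tilde x|_v^{mM}(b_v/\rho_v)^T&\text{if $v$ is finite,}\\
M!\,|\tilde x|_v^{mM}\big(c(m+a_M)/\rho_v\big)^T&\text{if $v$ is infinite.}
\end{cases}
\]
By the product formula and $M!\leq M^T$, we obtain
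\[
\lambda\leq\frac{mMh}{T}+c\log(2m)\leq\frac{4h}{m+3}+c\log(2m)\leq c\log(2+h),
\]
which is a contradiction.

Thus $R$ is an invariant curve of degree $\delta\leq4h+2$. Its singular locus
is also invariant, so $R^\circ:=R\setminus\Sing\calF$ is smooth and is the leaf
through $x$.
\end{step}

\begin{step}[{\bf Analytic discs on the leaf}]
Let $p$ denote the residue characteristic of a finite place $v$, and set
\[
r_v:=
\begin{cases}
\rho_v/c&\text{if $v$ is infinite,}\\
\rho_v\,b_v^{-1}p^{-1/(p-1)}&\text{if $p\leq\delta$ or $b_v>1$,}\\
\rho_v&\text{otherwise.}
\end{cases}
\]
We claim that, for every $r<r_v$, there is an analytic map $\phi_v$ from the
closed disc of radius $r$ in $\CC_v$ to $R^\circ$ such that $\phi_v(0)=x$ and
$\phi_v'(0)=e$. Moreover, $|y\circ\phi_v|_v\leq1$ if $v$ is finite, and
$|y\circ\phi_v|_v\leq2$ if $v$ is infinite.

In the first two cases, take the flow of $D_v$. At a finite place, its
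convergence follows from $|a!|_v\geq p^{-a/(p-1)}$. A non-constant trajectory
does not meet a zero of $D_v$, so its image lies in $R^\circ$.

In the third case, $\theta_{ij}$ has integral coefficients. Let $\mu$ be a
component of $\theta_{ij}(x)$ of maximal absolute value. Choose
$\zeta\in\CC_v$ with $0<|\zeta|_v<1$, and define coordinates $z$ by
$y=y(x)+\zeta\mu z$. On the polydisc $|z|_v\leq1$, the components of
$\mu^{-1}\theta_{ij}$ are congruent to those of $\mu^{-1}\theta_{ij}(x)$ modulo
the maximal ideal. So the intersection $U$ of $R$ with this polydisc is an
affinoid curve in $R^\circ$.

Let $\ell$ be a linear form with integral coefficients and general reduction.
Then $\ell(z)$ is finite on the reduction of $U$. By \cite[6.3.5/1]{BGR84}, it
therefore defines a finite map from $U$ to the closed unit disc. This map is
\'etale, because $|\ell(\mu^{-1}\theta_{ij})|_v=1$ on $U$. Its degree is at
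most $\delta<p$, so the Galois closure of each connected component has degree
prime to $p$. A finite \'etale Galois cover of a disc of degree prime to $p$ is
trivial by \cite[Theorem 6.3.2]{Ber93}. Hence the map has a section through
$x$. The derivative of this section at $0$ is a unit multiple of
$\zeta\theta_{ij}(x)$. Rescaling the parameter gives $\phi_v$ on the disc of
radius $|\zeta|_v\rho_v$, and the claim follows by letting $|\zeta|_v\to1$.
\end{step}

\begin{step}[{\bf Cyclic covers}]
Let $Q\geq1$ be a power of $2$, and suppose that $R^\circ$ has a connected
cyclic \'etale cover of degree $Q$. We prove that
\begin{equation}\label{eq-cover}
Q\,\delta\,(\lambda-\log\delta-\log Q-c)\leq2(h+\log2).
\end{equation}
The cover is given by $w^Q=g$, where $g$ is a rational function on $R$ whose
divisor on $R^\circ$ is divisible by $Q$. We may assume that $g(x)=1$, and we
regard $w$ as a power series with $w(0)=1$. Choose a homogeneous form $G$ with
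$G(x)\neq0$ such that $Gw^l$ has no pole over $R^\circ$ for $0\leq l<Q$.

The series $w\circ\phi_v$ is meromorphic on the disc of radius $r$, where $r$
has to be replaced by $r/(4Q)$ if $v\mid2$. At an infinite place, this follows
from simple connectedness. At a finite place, $g\circ\phi_v$ is the product of
the $Q$-th power of a rational function and a unit $1+\psi$, with $\psi(0)=0$
and $|\psi|_v<1$. The binomial series for $(1+\psi)^{1/Q}$ converges if $p$ is
odd. If $p=2$, it converges on the smaller disc, where $|\psi|_v<|4Q|_v$. Thus,
in the chart used at $v$, each $Gw^l$ is bounded and analytic on this disc.

Take the parameter $\tau$ and the lift to the cone to be rational. By
Eisenstein's theorem, there is a finite set $S$ of places outside which the
expansions of the coordinates and of all $Gw^l$ are integral. Enlarge $S$ so
that it contains the infinite places and $|\tilde x|_v=\rho_v=1$ for
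$v\notin S$. Since $\sum_{p\leq\delta}(\log p)/(p-1)\leq\log\delta+c$, we can
choose discs as above, with radii $r_v'$ for $v\in S$, such that
\[
\lambda':=\sum_{v\in S}n_v\log r_v'\geq\lambda-\log\delta-\log Q-c.
\]
We may assume that $\lambda'>0$, since otherwise \eqref{eq-cover} is trivial.

Now let $m\to\infty$ with all these data fixed. Let $P$ run over monomials
forming a basis of the forms of degree $m$ on $R$. The series $PGw^l$ with
$0\leq l<Q$ are linearly independent, and their number is $M=Q\delta m+O(1)$.
Let $\Delta$ be their determinant from Lemma \ref{lem-det}. We have
$|\Delta|_v\leq1$ for $v\notin S$. For $v\in S$, Cauchy's inequality in the
parameter of $\phi_v$ gives
\[
|\Delta|_v\leq A_v^M\,|\tilde x|_v^{mM}\,(r_v')^{-T},
\]
with $A_v$ independent of $m$, and with an additional factor $M!\,2^{mM}$ at
the infinite places. The product formula yields
\[
\frac{M(M-1)}2\,\lambda'\leq T\lambda'\leq mM(h+\log2)+O(M\log M).
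\]
Dividing by $mM$ and passing to the limit, we obtain \eqref{eq-cover}.
\end{step}

\begin{step}[{\bf Conclusion}]
Assertion (2) follows from \eqref{eq-cover} with $Q=1$, together with
\eqref{eq-lambda} and $\delta\leq4h+2$. If $R^\circ$ is neither $\PP^1$ nor
$\Aff^1$, then its first Betti number is positive, so it has connected cyclic
\'etale covers of all degrees. Choose $Q$ with $2h+3\leq Q<4h+6$. The expression
in parentheses on the left of \eqref{eq-cover} is then at least $1$, and we get
$Q\leq2(h+\log2)$. This contradiction proves (1). \qed
\end{step}

\section{Foliations with numerically semi-ample canonical divisor}
\label{sec-abund}

\begin{proof}[Proof of Theorem \ref{thm-abund}]
Let $f\colon X\to Z$ be the fibration defined by the semi-ample divisor. We have
to show that $\kappa(K_{\calF})=\dim Z$. Let $A_1\subset\Alb(X)$ be the abelian
subvariety generated by the differences of points of a general fiber, and set
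$A_2:=\Alb(X)/A_1$. By Poincar\'e reducibility, there are morphisms
$\alpha_j\colon X\to A_j$ and an integer $m>0$ such that
\[
mK_{\calF}\sim f^*N+\alpha_1^*P_1+\alpha_2^*P_2,
\]
where $N$ is ample and $P_j\in\Pic^0(A_j)$. Here $\alpha_2$ is constant on a
general fiber, and the differences of points of its image under $\alpha_1$
generate $A_1$. In particular, $\alpha_2$ factors through a rational map
$Z\dashrightarrow A_2$.

If $P_1$ is torsion, then a multiple of $K_{\calF}$ is, on suitable birational
models, the pullback of a big divisor on $Z$. In this case we are done.

Suppose that $P_1$ is not torsion. Its canonical height
$\hat h_{P_1}\colon A_1(\Qb)\to\mathbb R$ is a homomorphism, and it is non-zero
by the non-degeneracy of the N\'eron--Tate pairing (see
\cite[Chapter 9]{BG06}). Choose $q$ with $\hat h_{P_1}(q)<0$. Let $W$ be the
component dominating $Z$ of the $l$-fold fiber product of $X$ over $Z$, where
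$l=\dim A_1$. The morphism
\[
W\to Z\times A_1,\qquad
(x_1,\dots,x_l)\mapsto\Big(f(x_1),\ \sum_j\alpha_1(x_j)\Big),
\]
is surjective. Complete it to a generically finite dominant rational map
$\psi\colon W\dashrightarrow Z\times\PP^s\times A_1$. The pullback of an ample
divisor by $\psi$ is big. Hence, on a dense open subset $W_0\subset W$, each
$h(x_j)$ is bounded by a linear function of an ample height of
$\psi(x_1,\dots,x_l)$.

Fix a Zariski dense set $\Xi\subset(Z\times\PP^s)(\Qb)$ of bounded height, on
which $Z\dashrightarrow A_2$ is defined. Such a set is obtained by pulling back
the points whose coordinates are roots of unity under a finite map onto a
projective space. For each integer $t\geq1$, the preimage in $W_0$ of
$\Xi\times(tq+(A_1)_{\mathrm{tors}})$ is Zariski dense. Its points satisfy
\[
h(x_j)\leq ct^2\quad\text{and}\quad
m\sum_jh_{K_{\calF}}(x_j)\leq t\,\hat h_{P_1}(q)+c,
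\]
with $c$ independent of $t$. Each projection $W\to X$ is dominant. Therefore
there is a constant $c'>0$ such that, for all large $t$, the set
\[
\{x\in X(\Qb)\mid h(x)\leq ct^2,\ h_{K_{\calF}}(x)\leq-c't\}
\]
is Zariski dense. This contradicts Theorem \ref{thm-main}.
\end{proof}

\end{document}
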